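\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{microtype}
\usepackage{hyperref}

\title[The failure of \(\ell^2\)-torsion approximation]{The failure of \(\ell^2\)-torsion approximation for a hyperbolic 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand*{\Z}{\mathbb Z}
\newcommand*{\Q}{\mathbb Q}
\newcommand*{\R}{\mathbb R}
\newcommand*{\C}{\mathbb C}
\newcommand*{\F}{\mathbb F}
\newcommand*{\detp}{{\det}'}
\newcommand*{\detfk}{{\det}^{(2)}}
\newcommand*{\tauan}{\tau_{\mathrm{an}}}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\begin{abstract}
We construct a closed hyperbolic 3-manifold for which the approximation conjecture for \(\ell^2\)-torsion is false, in its cellular and in its analytic form.  With coefficients in a flat line bundle, the manifold has exhausting towers of acyclic regular coverings whose torsion grows at an arbitrarily small exponential rate.  The defect is caused entirely by small singular values.  The same method shows that Fuglede--Kadison determinants fail to approximate over free groups and over the group of every hyperbolic knot.
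\end{abstract}

\maketitle

\section{Introduction}

Let \(N\) be a closed orientable hyperbolic 3-manifold with a fixed triangulation.  A \emph{residual chain} in a group is a nested sequence of finite index normal subgroups with trivial intersection.  A residual chain in \(\pi_1(N)\) determines regular coverings \(N_i \rightarrow N\), and we call such a sequence a \emph{tower}.  Write \(\detp\) for the product of the nonzero singular values of a linear map.  If \(E\) is a unitary local system on \(N_i\) and \(d_1, d_2, d_3\) are the differentials of \(C_*(N_i;E)\), we set
\[ \tau(N_i;E) = \frac{\detp d_2}{\detp d_1 \cdot \detp d_3}, \]
and we omit \(E\) if it is the trivial system \(\C\).  In the acyclic case this is the Reidemeister torsion.  By the theorem of Cheeger and M\"uller \cite{Cheeger,Mueller} it then agrees with the suitably normalized Ray--Singer torsion \(\tauan(N_i;E)\).  Replacing \(\detp\) by the Fuglede--Kadison determinant \(\detfk\) on the universal covering and taking the logarithm gives the \emph{\(\ell^2\)-torsion}, which with our sign equals \(\vol(N)/6\pi\) \cite[Theorem~4.3]{Lueck:Book}.  The \emph{approximation conjecture} for \(\ell^2\)-torsion \cite{Lueck:Survey} predicts that in every tower
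\begin{equation} \label{eq:conjecture}
\lim_{i \rightarrow \infty} \frac{\log \tau(N_i)}{\vol(N_i)} = \frac{1}{6\pi} \quad \text{and} \quad \lim_{i \rightarrow \infty} \frac{\log \tauan(N_i)}{\vol(N_i)} = \frac{1}{6\pi}.
\end{equation}

The normalized spectral measures are known to converge \cite{Lueck:Approximating}, so the conjecture is a statement about singular values near zero.  For the cyclic coverings of a knot complement these are well understood.  Kammeyer \cite{Kammeyer:Shrinkage} computed the \emph{shrinkage rates} at which the spectral gap closes.  They are finite, and this is the reason why torsion approximation holds for such coverings.  For towers, Bergeron and Venkatesh \cite{BV} proved convergence for coefficient systems with a uniform spectral gap, and L\^e \cite{Le} proved that the torsion in \(H_1(N_i;\Z)\) grows at most at the predicted rate.

Three negative results come closest to ours.  Brock and Dunfield \cite{BD} found hyperbolic 3-manifolds which converge to \(\mathbb H^3\) in the sense of Benjamini--Schramm and violate the analytic limit formula, but these do not form a tower.  Guo \cite{Guo} constructed cofinal sequences of coverings by link complements.  They have no torsion in homology, but in the presence of Betti numbers homological torsion differs from \(\tau\) by regulators.  Finally, Kammeyer \cite{Kammeyer:Counterexample} recently refuted the general approximation conjecture for determinants of matrices over group rings.  To our knowledge \eqref{eq:conjecture} has remained open.  Our main theorem shows that almost all of the predicted growth can be lost, even if no regulators are present.

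\begin{theorem} \label{thm:main}
There are a closed orientable hyperbolic 3-manifold \(N\) and a character \(\omega \colon \pi_1(N) \rightarrow \{\pm 1\}\) with the following property.  For every \(\varepsilon > 0\) there is a tower \((N_i)\) over \(N\) such that \(H_*(N_i;\C_\omega) = 0\) for all \(i\) and
\[ \limsup_{i \rightarrow \infty} \frac{|\log \tau(N_i;\C_\omega)|}{\vol(N_i)} \le \varepsilon. \]
\end{theorem}

The coefficients can be removed by passing to double coverings.

\begin{theorem} \label{thm:untwisted}
Each of the two formulas in \eqref{eq:conjecture} fails for some tower over this manifold \(N\).  Moreover, for every \(\varepsilon > 0\) there is a tower \((N_i')\) over \(N\) with
\[ \limsup_{i \rightarrow \infty} \frac{\log \tau(N_i')}{\vol(N_i')} \le \frac{1}{12\pi} + \varepsilon. \]
\end{theorem}

The missing volume is found in an arbitrarily small neighborhood of zero in the spectrum.

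\begin{theorem} \label{thm:small}
Consider the tower of Theorem~\ref{thm:main} and let \(0 < \delta \le 1\).  If \(\sigma\) runs through the singular values of \(d_2\) on \(C_2(N_i;\C_\omega)\), with multiplicity, then
\[ \liminf_{i \rightarrow \infty} \frac{1}{\vol(N_i)} \sum_{0 < \sigma < \delta} \log \frac{1}{\sigma} \ \ge \ \frac{1}{6\pi} - \varepsilon. \]
\end{theorem}

The manifold \(N\) is built for the purpose.  We do not decide the conjecture for knot complements or for congruence towers.  If one is free to choose the operator, however, the method applies to every hyperbolic knot.

\begin{theorem} \label{thm:groups}
Let \(G\) be a nonabelian free group of finite rank or the fundamental group of an orientable hyperbolic 3-manifold of finite volume.  Then there is \(A \in \Z G\) with \(\detfk A \ge 2\) such that for every \(\varepsilon > 0\) some residual chain \((G_i)\) satisfies
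\[ (\detp A_i)^{1/[G:G_i]} \le 1 + \varepsilon \quad \text{for all } i, \]
where \(A_i\) denotes multiplication by \(A\) on \(\C[G/G_i]\).
\end{theorem}

Let us describe the mechanism.  The manifold \(N\) is the orientation covering of a manifold \(M\) which differs from a surface bundle only along six solid tori and solid Klein bottles.  Its torsion is essentially \(|\det(1-t)|\) for a \emph{transfer map} \(t\) on the twisted homology of the surface.  In an orientable manifold, Poincar\'e duality would force \(t\) to be invertible.  In our nonorientable \(M\) it is zero for the coefficients \(\C_\omega\).  We then find a residual chain for which most irreducible representations of the quotients split, on the infinite cyclic covering of \(M\), into summands that are trivial somewhere along a long stretch.  For these representations \(t\) is nilpotent, so that \(\det(1-t) = 1\).

Cutting an operator into finite pieces with the independent coordinates of a wreath product is an idea from the spectral theory of lamplighter groups, see Grigorchuk--\.Zuk \cite{GZ} and Grabowski \cite{Grabowski}.  Our building blocks are books of \(I\)-bundles as in Culler--Shalen \cite{CS}.  That the chain has trivial intersection rests on a theorem of Jaikin-Zapirain \cite{Jaikin}.

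Section~\ref{sec:opaque} contains the construction of residual chains from wreath products.  In Section~\ref{sec:blocks} we introduce blocks and their transfer maps, and in Section~\ref{sec:manifold} we assemble them to a hyperbolic manifold.  Section~\ref{sec:excursion} uses free pro-\(p\) groups to supply the finite quotients that Section~\ref{sec:opaque} asks for.  Theorems~\ref{thm:main}, \ref{thm:untwisted} and~\ref{thm:small} are proven in Section~\ref{sec:proof}.  Section~\ref{sec:groups} treats Theorem~\ref{thm:groups} and ends with some questions.

\section{Opaque representations}
\label{sec:opaque}

Let \(Y\) be a finite connected CW complex with disjoint connected subcomplexes \(\partial_0 Y\) and \(\partial_1 Y\).  Let \(X\) be obtained by identifying these subcomplexes and set \(G = \pi_1(X)\).  The infinite cyclic covering \(X_\infty\) is a row of copies \(Y_j\) of \(Y\), indexed by \(j \in \Z\), with \(\partial_1 Y_j = \partial_0 Y_{j+1}\).  We call a union of \(m\) consecutive copies a \emph{stretch} of length \(m\).  Closing up a stretch of length \(n\) gives the \(n\)-fold cyclic covering \(X_n\).

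For a finite group \(H\), an \emph{\(H\)-bundle} is a principal \(H\)-covering.  Over a connected space this is the same as a conjugacy class of holonomy homomorphisms from the fundamental group to \(H\).

\begin{definition}
A bundle over \(X_\infty\) is \emph{supported} in a stretch if it is trivial over the closure of the complement of that stretch.  A set \(\Theta\) of such bundles, with varying finite groups and stretches, is \emph{separating} if every nontrivial element of \(\pi_1(X_\infty)\) has nontrivial holonomy in some member of~\(\Theta\).
\end{definition}

Let \(\theta\) be an \(H\)-bundle supported in a stretch of length \(r\) and let \(n > r\).  The stretch embeds into \(X_n\), and extending trivially we obtain a bundle \(\theta_n\) over \(X_n\).  The composite covering \(\theta_n \rightarrow X_n \rightarrow X\) has a monodromy homomorphism
\begin{equation} \label{eq:wreath}
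G \longrightarrow H \wr \Z/n = H^n \rtimes \Z/n,
\end{equation}
whose kernel we denote by \(G(\theta,n)\).  It maps \(\pi_1(X_\infty)\) to \(H^n\), and the \(n\) coordinates are the holonomies of the \(n\) translates of the pullback of \(\theta_n\).

We consider complex local systems on stretches with finite holonomy group.  We also allow the variant in which only holonomy groups of odd order are considered.  In that variant all finite groups in this section are required to have odd order.

\begin{definition} \label{def:opaque}
A \emph{notion of opacity} is a class of such local systems, called \emph{opaque}, which is closed under isomorphisms, deck translations, direct sums and direct summands, and which contains every local system whose restriction to a substretch is opaque.  A representation of a finite quotient of \(G\) is \emph{opaque} if its local system is opaque on some stretch.
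\end{definition}

For a finite index normal subgroup \(G'\) of \(G\), the sum of all opaque subrepresentations of \(\C[G/G']\) is opaque.  Let \(\beta(G') \in [0,1]\) be its dimension divided by \([G:G']\).

\begin{proposition} \label{prop:chain}
Fix a notion of opacity, a separating set \(\Theta\) and a finite index normal subgroup \(G_0\) with \(\beta(G_0) = 1\).  For every \(\eta > 0\) there is a residual chain of the form
\[ G_i = G_{i-1} \cap G(\theta_i,n_i), \qquad \theta_i \in \Theta, \quad n_i \text{ odd}, \]
such that \(\beta(G_i) \ge 1 - \eta\) for all \(i\).
\end{proposition}

\begin{proof}
We first show that for fixed \(G'\) and \(\theta\) we have
\begin{equation} \label{eq:beta}
\liminf_{n \rightarrow \infty} \beta(G' \cap G(\theta,n)) \ge \beta(G'),
\end{equation}
where \(n\) runs through the odd numbers.  Let \(V \subset \C[G/G']\) be the largest opaque subrepresentation.  By translation invariance there is \(m\) such that \(V\) is opaque on every stretch of length \(m\).  Let \(\theta\) have group \(H\) and support of length \(r\), and set \(L = H \wr \Z/n\).  On a stretch of length \(m\) the nontrivial coordinates of \eqref{eq:wreath} are contained in a cyclic interval of \(m+r\) indices.  Translating the stretch moves this interval through all positions.

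As a representation of \(H^n\), the space \(\C[L]\) is a multiple of \(\C[H]^{\otimes n}\).  Let \(V_n \subset \C[L]\) be the sum of the irreducible constituents \(\pi_1 \otimes \cdots \otimes \pi_n\) in which some \(m+r\) cyclically consecutive factors are trivial.  This subspace is \(L\)-invariant.  If constituents are weighted by dimension and multiplicity, the factors are independent and each is trivial with probability \(1/|H|\).  Looking at disjoint intervals, we get
\[ \frac{\dim V_n}{|L|} \ge 1 - \left(1 - |H|^{-(m+r)}\right)^{\lfloor n/(m+r) \rfloor} \longrightarrow 1. \]
On \(X_\infty\) the local system \(V \otimes V_n\) is a finite direct sum of local systems, each of which is isomorphic to a multiple of \(V\) on some stretch of length \(m\).  Hence \(V \otimes V_n\) is opaque on any stretch that contains all of these.  It is a subrepresentation of \(\C[G/G' \times L]\), which as a representation of \(G\) is a multiple of the regular representation of \(G/(G' \cap G(\theta,n))\).  This proves \eqref{eq:beta}.

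Now enumerate the nontrivial elements \(\gamma_1, \gamma_2, \ldots\) of \(G\).  If \(\gamma_i\) lies in \(\pi_1(X_\infty)\), choose \(\theta_i \in \Theta\) in which it has nontrivial holonomy.  Otherwise choose \(\theta_i\) arbitrarily.  In both cases \(\gamma_i \notin G(\theta_i,n)\) for all large \(n\).  By \eqref{eq:beta} we can pick an odd such number \(n = n_i\) with \(\beta(G_i) \ge \beta(G_{i-1}) - 2^{-i}\eta\).
\end{proof}

\section{Blocks and transfer maps}
\label{sec:blocks}

Let \(\Sigma\) be a closed connected surface of negative Euler characteristic.  Let \(c \subset \Sigma\) be a nonempty union of disjoint two-sided simple closed curves with connected complement.  For each component of \(c\) we take one of the following two \emph{bindings}.
\begin{itemize}
\item A solid torus with an annulus in its boundary that runs \(q = 5\) times around the core.  The rest of the boundary is another annulus.
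\item A solid Klein bottle with an annulus in its boundary that runs \(q = 2\) times around the core.  The rest of the boundary consists of two M\"obius bands.
\end{itemize}
To see the second one, take the mapping torus of complex conjugation on the unit disk.  The points \(\pm \mathrm{i}\) sweep out the core of the annulus and the points \(\pm 1\) sweep out the cores of the M\"obius bands.

\begin{definition}
The \emph{block} \(W\) with these data is obtained from \(\Sigma \times [0,1]\) by gluing the annuli to a regular neighborhood of \(c \times \{1\}\) in \(\Sigma \times \{1\}\).  We write \(\partial_0 W = \Sigma \times \{0\}\) and denote the other boundary component by \(\partial_1 W\).  The \emph{marked curves} on \(\partial_0 W\) are the components of \(c\).  Those on \(\partial_1 W\) are the cores of the annuli and M\"obius bands contributed by the bindings.
\end{definition}

The group \(\pi_1(W)\) arises from \(\pi_1(\Sigma)\) by adjoining, for each component of \(c\), a \(q\)-th root \(z\) of that curve, represented by the core of the binding.  Up to simple homotopy equivalence, the pair \((W,\partial_0 W)\) has one 1-cell and one 2-cell for each binding, and the differential between them is
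\begin{equation} \label{eq:binding}
1 + z + \cdots + z^{q-1}.
\end{equation}
Call a local system \(E\) of finite-dimensional vector spaces \emph{admissible} if \eqref{eq:binding} acts invertibly for every binding.  In that case we have the \emph{transfer map}
\[ t_W \colon H_1(\partial_1 W;E) \longrightarrow H_1(W;E) \xleftarrow{\ \cong\ } H_1(\partial_0 W;E). \]
The same definition applies to a row of blocks, in which \(\partial_0\) of each block is glued to \(\partial_1\) of the preceding one.  The transfer map of a row is the composition of the transfer maps of its blocks.

\begin{lemma} \label{lemma:book}
A block \(W\) is aspherical, its boundary components are \(\pi_1\)-injective and \(\pi_1(W)\) contains no \(\Z^2\).  Suppose that \(1 \neq \gamma \in \pi_1(W)\) preserves two distinct boundary components \(\Omega, \Omega'\) of the universal covering, where \(\Omega\) covers \(\partial_k W\).  View \(\gamma\) as a closed curve in \(\partial_k W\) by means of \(\Omega\).
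\begin{enumerate}[(i)]
\item The curve \(\gamma^2\) can be homotoped off the marked curves in \(\partial_k W\).
\item If \(\Omega'\) also covers \(\partial_k W\), then \(\gamma\) is homotopic in \(\partial_k W\) to a power of a marked curve.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut \(W\) along the vertical annuli over the boundary of the neighborhood of \(c\).  The pieces are the slightly enlarged bindings and one \emph{page}, which is the product of an interval and a surface of negative Euler characteristic.  The annuli are \(\pi_1\)-injective on both sides.  So \(W\) is aspherical and its universal covering is a tree of lifted pages and lifted bindings.  A lifted binding is a solid cylinder which meets \(2q \ge 4\) pages in cyclic order, and between any two consecutive pages lies a strip of the boundary.  Hence each boundary component is a union of strips and sides of pages, arranged along a subtree.  In particular it is simply connected.

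If \(\Z^2\) acts on a tree without inversions, then it fixes a vertex or some nontrivial element fixes a line pointwise.  Neither happens here, because the vertex groups are free and no nontrivial element preserves two boundary strips of a lifted page.

Two different strips of one binding are adjacent to at most one common page.  Thus the subtrees of \(\Omega\) and \(\Omega'\) have at most one page in common, and their intersection is bounded or empty.  The element \(\gamma\) fixes a vertex of this intersection or the shortest path between the subtrees.  Either way it fixes a vertex of the subtree of \(\Omega\).  So \(\gamma\) is homotopic into a side of the page, an annulus or a M\"obius band, which gives~(i).

In case~(ii) the subtrees have no page in common, since the two sides of a page cover different components of \(\partial W\).  If one of our subtrees contains a page, it contains all adjacent bindings.  Therefore the fixed vertex found above is a binding, and \(\gamma\) preserves the strip in which it meets \(\Omega\).
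\end{proof}

We now define the blocks that we shall use.  Let \(S = U \cup B\) be the union of a one-holed torus \(U\) and a one-holed Klein bottle \(B\).  This is the closed nonorientable surface with four crosscaps, and
\[ \pi_1(S) = \langle x,y,b,b' \mid xyx^{-1}y^{-1} = b^2 b'^2 \rangle. \]
Define \(\omega \colon \pi_1(S) \rightarrow \{\pm 1\}\) by \(\omega(x) = \omega(y) = \omega(b) = 1\) and \(\omega(b') = -1\).  This character is dual to the one-sided curve \(b'\).  It differs from the trivial character and from the orientation character \(w\).

\medskip
\noindent \emph{The block \(R\).}  Let \(c_1 \subset B\) be the two-sided nonseparating curve \(bb'\).  Its complement in \(S\) is a two-holed torus, in which we let \(c_2\) be a band sum of \(x\) with one boundary circle.  Then \(c_1 \cup c_2\) has connected complement and \(\omega(c_1) = \omega(c_2) = -1\).  Recording the crossings of a loop with \(c_1\) and \(c_2\) gives an epimorphism
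\[ \nu \colon \pi_1(S) \longrightarrow F_2 = \langle \xi_1, \xi_2 \rangle. \]
Let \(R\) be the block with two solid torus bindings along \(c_1\) and \(c_2\), with cores \(z_1\) and \(z_2\).  We identify \(\partial_1 R\) with \(S\), using the identity away from the annuli.  An arc across the \(j\)-th new annulus and the corresponding arc across the old one form a curve on the boundary of the solid torus which meets \(c_j\) once.  So the two arcs differ by \(z_j^{r_j}\) with \(r_j\) prime to~\(5\).  A Dehn twist in the identification changes \(r_j\) by \(5\), and we choose the identification so that \(r_1\) and \(r_2\) are even.  Then \(\omega\) extends over \(R\) by \(\omega(z_j) = -1\), and the extension restricts to \(\omega\) on \(\partial_1 R\).

\medskip
\noindent \emph{The row \(C\).}  Let \(C_1\) be the block over \(S\) with one solid Klein bottle binding along \(x\).  Then \(S' = \partial_1 C_1\) equals \(U' \cup B\) for a one-holed Klein bottle \(U'\), and
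\begin{equation} \label{eq:sprime}
\pi_1(S') = \langle a,a',b,b' \mid a^2 a'^2 = b^2 b'^2 \rangle, \qquad a^2 = x, \quad a'^2 = yx^{-1}y^{-1},
\end{equation}
where \(a, a'\) are the marked curves and the last two equations hold in \(\pi_1(C_1)\).  Let \(C_2\) be the block over \(S'\) with one solid Klein bottle binding along the two-sided nonseparating curve \(e = aa'\) in \(U'\).  Then \(\partial_1 C_2 = U'' \cup B\) for another one-holed Klein bottle \(U''\).  Set \(C = C_1 \cup C_2\).  It is the union of a product \(B \times [0,1]\) and a part \(C_U\) lying over \(U\).  We extend \(\omega\) over \(C\) so that it is trivial on \(C_U\).  On both boundary components \(\omega\) is dual to \(b'\), and the complement of a M\"obius band around \(b'\) is a disk with three crosscaps.  Hence we can and do identify \(\partial_1 C\) with \(S\) preserving \(\omega\).

\begin{lemma} \label{lemma:transfer}
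Let \(k\) be a field of characteristic different from two.
\begin{enumerate}[(i)]
\item On \(R\) and on \(C\), the trivial system \(\F_3\) is admissible, and so is \(\omega \otimes E\) for every local system \(E\) over \(k\) with holonomy group of odd order.
\item The transfer map \(t_C\) is zero for the coefficients \(k_\omega\) and has rank at most one for the coefficients \(\F_3\).
\end{enumerate}
\end{lemma}

\begin{proof}
For the trivial system, \eqref{eq:binding} equals \(2\) or \(5\).  If \(u\) is the holonomy of \(E\) along a core, then \eqref{eq:binding} acts on \(\omega \otimes E\) as \(1+u\) for \(q = 2\) and as \((1+u^5)(1+u)^{-1}\) for \(q = 5\).  An operator of odd order does not have the eigenvalue \(-1\), so (i) follows.

In (ii) both coefficient systems are trivial on \(C_U\) and \(2\) is invertible.  By \eqref{eq:sprime} we have \(2e = x - x = 0\) in \(H_1(C_U)\).  The homology \(H_1(U'')\) is generated by the cores of the two M\"obius bands of \(C_2\), and twice each of them is homologous to \(\pm e\).  So \(t_C\) vanishes on the image of \(H_1(U'')\).  The quotient of \(H_1(\partial_1 C)\) by this image embeds into the first homology of the closed Klein bottle \(\partial_1 C/U'' = B/\partial B\).  With coefficients \(\F_3\) the latter has dimension one.  With coefficients \(k_\omega\) the Klein bottle has \(H_0 = H_2 = 0\) because \(\omega \neq 1, w\) on it, and hence \(H_1 = 0\) by the Euler characteristic.
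\end{proof}

\section{The manifold}
\label{sec:manifold}

Let \(f, g, h\) be homeomorphisms of \(S\) which act trivially on \(H_1(S;\Z/2)\).  We form the row
\[ Y = R \cup_f R \cup_g C \]
and let \(M\) be the closed manifold obtained by gluing \(\partial_0 Y\) to \(\partial_1 Y\) with \(h\).  Each of the three maps goes from \(\partial_0\) of a block to \(\partial_1\) of the preceding one.  They preserve \(\omega\), which therefore becomes a character of \(G = \pi_1(M)\).

We say that two systems of curves \emph{fill} a surface if no homotopically nontrivial closed curve can be homotoped off the first system and also off the second.

\begin{lemma} \label{lemma:gluing}
The maps \(f,g,h\) can be chosen with the following properties.
\begin{enumerate}[(i)]
\item The map \(f\) acts trivially on \(H_1(S;\Z/5)\).
\item The homomorphism \(\nu \circ g_*\) sends \(x, y, b\) to elements with classes \((1,0)\), \((0,1)\), \((0,3)\) in \(H_1(F_2;\Z/9)\).
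\item With coefficients \(\F_3\) we have \(t_Y \circ h_* \circ t_Y = 0\).
\item On each of the three gluing surfaces, the marked curves of the two adjacent blocks fill.
\end{enumerate}
\end{lemma}

\begin{proof}
An automorphism of the first integral homology of a closed nonorientable surface is induced by a homeomorphism if it preserves the intersection form modulo two.  This is due to McCarthy--Pinkall and Gadgil--Pancholi \cite{GP}.  We have \(H_1(S;\Z) = \Z^3 \oplus \Z/2\), where \(x,y,b\) is a basis of the free summand.  So every matrix in \(\mathrm{SL}_3(\Z)\) which is congruent to the identity modulo two is realized by a homeomorphism of the permitted kind.  These matrices surject onto \(\mathrm{SL}_3(\Z/9)\).

Take the identity for \(f\).  The group \(\mathrm{SL}_3(\Z/9)\) acts transitively on the epimorphisms \((\Z/9)^3 \rightarrow (\Z/9)^2\), so we find \(g\) with~(ii).  By Lemma~\ref{lemma:transfer}, the map \(t_Y\) has rank at most one on \(\F_3^3\).  We choose \(h\) to move its image into its kernel, which gives~(iii).

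The surface \(S\) admits a pseudo-Anosov homeomorphism \(\varphi\) \cite{Penner,Strenner}.  Passing to a power, we may assume that \(\varphi\) acts trivially on \(H_1(S;\Z/90)\).  For any two nonempty systems \(\alpha, \alpha'\) of disjoint essential curves, \(\varphi^n(\alpha)\) and \(\alpha'\) fill when \(n\) is large.  Indeed, on the orientation covering their distance in the curve complex tends to infinity \cite{MM}.  Replacing \(f,g,h\) by \(f\varphi^n, g\varphi^n, h\varphi^n\) achieves~(iv) and keeps (i)--(iii).
\end{proof}

We fix such a choice and let \(N\) be the orientation covering of \(M\).

\begin{proposition} \label{prop:hyperbolic}
The manifold \(N\) is hyperbolic.  The group \(G\) is torsion-free and its nontrivial elements have cyclic centralizers.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma:book}, the manifold \(M\) is aspherical and \(G\) acts on the tree whose vertices are the lifts of the four blocks and whose edges are the lifts of the four surfaces between them.  Suppose that \(G\) contains \(\Z^2\).  This subgroup fixes no vertex, so some \(\gamma \neq 1\) fixes a line pointwise.  At each edge of the line, Lemma~\ref{lemma:book}\,(i) applies on both sides.  By Lemma~\ref{lemma:gluing}\,(iv), the edge cannot lie over one of the three gluing surfaces.  So all edges of the line lie over \(S'\).  Now Lemma~\ref{lemma:book}\,(ii) says that \(\gamma\) is homotopic in \(S'\) both to a power of \(e\) and to a power of \(a\) or \(a'\).  This is impossible, since these curves are represented by distinct closed geodesics.

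Thus \(N\) is closed, orientable and aspherical without \(\Z^2\) in its fundamental group.  By geometrization it is hyperbolic, see \cite[Chapter~1]{AFW}.  The group \(G\) is then word hyperbolic, and it is torsion-free because \(M\) is aspherical.  This implies the statement on centralizers.
\end{proof}

\section{An excursion to free pro-\texorpdfstring{\(p\)}{p} groups}
\label{sec:excursion}

We want to apply Section~\ref{sec:opaque} to \(X = M\), so we need a separating set of bundles on \(M_\infty\).  By Lemma~\ref{lemma:transfer} their groups should have odd order.

In a pro-\(3\) group every element has a unique square root and a unique fifth root, and these lie in the closed subgroup it generates.  Hence a homomorphism from \(\pi_1(\partial_0 W)\) to a finite \(3\)-group extends uniquely over a block \(W\), with the same image.  The following theorem says that no information is lost in this process.  We write \(\widehat{F}\) for the pro-\(3\) completion of a group \(F\) and refer to \cite{RZ} for the basic facts on free pro-\(p\) groups.

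\begin{theorem}[Jaikin-Zapirain \cite{Jaikin}] \label{thm:jaikin}
Let \(F\) be a free group of finite rank and let \(F = \Lambda_0 \le \Lambda_1 \le \cdots\) be subgroups of \(\widehat{F}\).  Suppose that \(\Lambda_{j+1}\) is generated by \(\Lambda_j\) and a finitely generated abelian group \(A_j\), and that \(\Lambda_j \cap A_j\) is a maximal abelian subgroup of \(\Lambda_j\).  Then the canonical map \(\Lambda_j *_{\Lambda_j \cap A_j} A_j \rightarrow \Lambda_{j+1}\) is an isomorphism for every \(j\).
\end{theorem}

Let \(M_+ \subset M_\infty\) be the half which starts at the copy of \(S'\) in \(Y_1\) and contains \(Y_2, Y_3, \ldots\).  Let \(F_3 \le \pi_1(S')\) be the free group with basis \(a, a', b\).

\begin{lemma} \label{lemma:embedding}
The inclusion \(F_3 \rightarrow \widehat{F}_3\) extends to an embedding of \(\pi_1(M_+)\) into \(\widehat{F}_3\).
\end{lemma}

\begin{proof}
The group \(\pi_1(M_+)\) is the union of an ascending chain of subgroups of \(G\) of the form \(\Lambda_0 = F_3\) and \(\Lambda_{j+1} = \Lambda_j *_{c = z^q} \langle z \rangle\), with \(1 \neq c \in \Lambda_j\) and \(q \in \{2,5\}\).  The first step adjoins \(b'\) according to \eqref{eq:sprime}, and each further step adjoins the core of one binding.  An element of \(\Lambda_j \setminus \langle c \rangle\) does not commute with \(z\), by the normal form in an amalgam.  Since the centralizer of \(c\) in \(G\) is cyclic and contains \(z\), it does not commute with \(c\) either.  So \(\langle c \rangle\) is maximal abelian in \(\Lambda_j\).  Suppose that \(\Lambda_j\) is already embedded and let \(A_j\) be generated by the \(q\)-th root of \(c\) in \(\widehat{F}_3\).  Then \(\Lambda_j \cap A_j = \langle c \rangle\), and Theorem~\ref{thm:jaikin} embeds \(\Lambda_{j+1}\).
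\end{proof}

Let \(\bar{x}, \bar{y}, \bar{b} \in F_2\) be the images of \(x,y,b\) under \(\nu \circ g_*\).  In view of \eqref{eq:sprime} we define
\[ \kappa \colon \widehat{F}_3 \longrightarrow \widehat{F}_2, \qquad a \mapsto \bar{x}^{1/2}, \quad a' \mapsto \bar{y}\bar{x}^{-1/2}\bar{y}^{-1}, \quad b \mapsto \bar{b}. \]

\begin{lemma} \label{lemma:kappa}
The homomorphism \(\kappa\) is injective.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:gluing}\,(ii), the elements \(\bar{x}, \bar{y}\) form a basis of \(\widehat{F}_2\), and there is \(\psi \colon \widehat{F}_2 \rightarrow \Z/9\) with values \(0, 1, 3\) on \(\bar{x}, \bar{y}, \bar{b}\).  The subgroup \(D = \psi^{-1}(3\Z/9\Z)\) has index three and is free pro-\(3\) with Schreier basis
\[ \bar{x}, \quad \bar{y}\bar{x}\bar{y}^{-1}, \quad \bar{y}^2\bar{x}\bar{y}^{-2}, \quad \bar{y}^3. \]
It contains \(\bar{b}\), and \(\psi|_D\) is a character of order three which vanishes on the first two basis elements but not on \(\bar{b}\).  Hence \(\kappa(a), \kappa(a'), \kappa(b)\) are linearly independent in the Frattini quotient of \(D\), so they are part of a basis of \(D\).
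\end{proof}

\begin{proposition} \label{prop:separating}
There is a separating set \(\Theta\) of bundles on \(M_\infty\) such that each member has a group of the form \(P \wr \Z/5\), with \(P\) a finite \(3\)-group, and has holonomy in \(P^5\) on every lift of \(C\).
\end{proposition}

\begin{proof}
Let \(\lambda \colon \widehat{F}_2 \rightarrow P\) be a continuous homomorphism to a finite \(3\)-group.  Let \(H = P^5 \rtimes \langle s \rangle\), where \(s\) has order five and shifts the coordinates.  We construct an \(H\)-bundle \(\theta_\lambda\) from left to right, starting with the trivial bundle on all \(Y_j\) with \(j \le 0\).

Suppose that a bundle on \(\partial_0 R\) has holonomy which factors through \(\nu\), say by \(\xi_j \mapsto h_j\).  Then \(c_1\) and \(c_2\) have trivial holonomy, so we can extend the bundle over \(R\) with arbitrary elements of order dividing five as holonomies of \(z_1\) and \(z_2\).  Recall that \(r_j\) is prime to five.  Thus for any \(u_1,u_2 \in H\) with \(u_j^5 = 1\) there is an extension whose holonomy on \(\partial_1 R\) factors through \(\nu\) by \(\xi_j \mapsto u_j h_j\).

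We use this twice in \(Y_1\).  In the first block we have \(h_j = 1\) and take \(u_j = s\).  The resulting holonomy is a character with values in \(\langle s \rangle\), and it is preserved by \(f\) according to Lemma~\ref{lemma:gluing}\,(i).  So in the second block we have \(h_j = s\), and we take
\[ u_j = v_j s^{-1} v_j^{-1} \quad \text{with} \quad v_j = (\lambda(\xi_j),1,1,1,1) \in P^5. \]
Then \(u_j h_j = v_j \cdot s^{-1} v_j^{-1} s\) lies in \(P^5\) and has first coordinate \(\lambda(\xi_j)\).  We arrive at \(\partial_0 C\) with holonomy in the \(3\)-group \(P^5\), and its first coordinate is \(\lambda \circ \nu \circ g_*\).

From here on we extend block by block, taking roots in \(P^5\).  For \(j \ge 2\) let \(P_j\) be the holonomy group of \(\partial_0 Y_j\).  It is also the holonomy group of \(Y_j \cup Y_{j+1}\).  By Lemma~\ref{lemma:gluing}\,(iii), the map
\[ H_1(\partial_0 Y_{j+2};\F_3) \longrightarrow H_1(Y_j \cup Y_{j+1};\F_3) \]
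is zero.  So \(P_{j+2}\) lies in the Frattini subgroup of \(P_j\), and \(P_j\) is trivial for large \(j\).  Hence \(\theta_\lambda\) is supported in a stretch.

Let \(\Theta\) consist of all translates of the bundles \(\theta_\lambda\).  By uniqueness of roots, the first coordinate of the holonomy of \(\theta_\lambda\) on \(M_+\) is the composition
\[ \pi_1(M_+) \longrightarrow \widehat{F}_3 \xrightarrow{\ \kappa\ } \widehat{F}_2 \xrightarrow{\ \lambda\ } P. \]
The first two maps are injective by Lemmas~\ref{lemma:embedding} and~\ref{lemma:kappa}.  So every nontrivial element of \(\pi_1(M_+)\) survives for some \(\lambda\).  Since every loop in \(M_\infty\) has a translate in \(M_+\), the set \(\Theta\) is separating.
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

Let \(E\) be a representation of a quotient of \(G\) of odd order, over a field of characteristic different from two.  The characters \(\omega\) and \(\omega w\) remain nontrivial on every subgroup of odd index in \(\pi_1(S)\).  So the homology of \(S = \partial_0 Y\) with coefficients \(\omega \otimes E\) is concentrated in degree one.  By Lemma~\ref{lemma:transfer}\,(i) we have the endomorphism
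\[ t^E = t_Y \circ h_* \quad \text{of} \quad H_1(S;\omega \otimes E). \]

\begin{lemma} \label{lemma:product}
We have \(H_*(M;\omega \otimes E) = 0\) if and only if \(1 - t^E\) is invertible.  If this is the case and \(E\) is unitary, then
\[ \tau(M;\omega \otimes E) = |\det(1 - t^E)| \cdot \prod_z \left|{\det}_{\omega \otimes E}(1 + z + \cdots + z^{q-1})\right|, \]
where \(z\) runs through the cores of the six bindings.
\end{lemma}

\begin{proof}
Let \(\iota_0, \iota_1 \colon C_*(S;\omega \otimes E) \rightarrow C_*(Y;\omega \otimes E)\) be induced by the inclusion and by \(h\).  Up to simple equivalence, the chain complex of \(M\) is the mapping cone of \(\iota_0 - \iota_1\) and that of \((Y,\partial_0 Y)\) is the mapping cone of \(\iota_0\).  In homology \(\iota_0\) is invertible and \(\iota_0 - \iota_1 = \iota_0 \circ (1 - t^E)\).  This gives the first claim.  We apply the multiplicativity of torsion \cite[Theorem~3.2]{Milnor} to both cones, with the same bases in homology.  It shows that their torsions differ by the factor \(|\det(1 - t^E)|\).  Filtering \((Y,\partial_0 Y)\) by blocks and using \eqref{eq:binding}, we see that its torsion is the product over the bindings.
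\end{proof}

We declare a complex local system \(E\) with holonomy group of odd order to be \emph{opaque} on a stretch of \(M_\infty\) if the transfer map of that stretch vanishes for the coefficients \(\omega \otimes E\).  Transfer maps respect direct sums and composition, so this is a notion of opacity.  A representation \(E\) is opaque if and only if \(t^E\) is nilpotent.  By Lemma~\ref{lemma:transfer}\,(ii) the trivial representation is opaque, so \(\beta(G) = 1\).

Given \(\eta > 0\), we apply Proposition~\ref{prop:chain} with \(G_0 = G\) and the set \(\Theta\) from Proposition~\ref{prop:separating}.  We obtain a residual chain \((G_i)\) with \(\beta(G_i) \ge 1 - \eta\) whose quotients \(Q_i = G/G_i\) have odd order.  Let \(M_i\) be the corresponding coverings.

\begin{proposition} \label{prop:acyclic}
We have \(H_*(M_i;\C_\omega) = 0\) for all \(i\).
\end{proposition}

\begin{proof}
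The group \(Q_i\) embeds into a product of groups \((P \wr \Z/5) \wr \Z/n\).  In each factor, \(\pi_1(C)\) maps to the normal \(3\)-subgroup \((P^5)^n\).  So the image of \(\pi_1(C)\) in \(Q_i\) lies in a normal \(3\)-subgroup, and therefore it acts trivially on every simple \(\F_3[Q_i]\)-module \(E\).  For such a module, Lemma~\ref{lemma:transfer}\,(ii) gives \(t^E = 0\) and Lemma~\ref{lemma:product} gives \(H_*(M;\omega \otimes E) = 0\).  Induction along a composition series shows \(H_*(M;\omega \otimes \F_3[Q_i]) = 0\).  The claim follows from the universal coefficient theorem.
\end{proof}

\begin{proposition} \label{prop:estimate}
There is a constant \(\mathrm{const}\), depending only on \(M\), such that
\[ \limsup_{i \rightarrow \infty} \frac{|\log \tau(M_i;\C_\omega)|}{|Q_i|} \le \mathrm{const} \cdot \eta. \]
\end{proposition}

\begin{proof}
Write \(\C[Q_i] = V \oplus V'\), where \(V\) is the sum of the opaque isotypic components and \(V'\) is the sum of the others.  Then \(\dim V' \le \eta |Q_i|\) and
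\[ \tau(M_i;\C_\omega) = \tau(M;\omega \otimes V) \cdot \tau(M;\omega \otimes V'). \]
Nilpotency of \(t^E\) is preserved by field automorphisms of \(\C\).  Hence \(V\) and \(V'\) are defined over \(\Q\).

Fix a triangulation of \(M\).  The operators \(d_k^* d_k\) for the coefficients \(\omega \otimes V'\) are restrictions of integer matrices to rational subspaces.  Their characteristic polynomials are therefore integral, so \(\detp d_k \ge 1\).  Their norms are bounded in terms of the triangulation alone.  It follows that
\[ |\log \tau(M;\omega \otimes V')| \le \mathrm{const} \cdot \dim V' \le \mathrm{const} \cdot \eta\, |Q_i|. \]

Since \(t^V\) is nilpotent, Lemma~\ref{lemma:product} says that \(\tau(M;\omega \otimes V)\) is the product of the absolute values of the six determinants of \eqref{eq:binding} on \(\omega \otimes V\).  Consider one core and let its image \(u \in Q_i\) have order \(m\).  The determinants of \eqref{eq:binding} on \(\omega \otimes V\) and on \(\omega \otimes V'\) are nonzero integers.  Their product is the determinant of \(1+u\) or of \((1+u^5)(1+u)^{-1}\) on \(\C[Q_i]\).  As \(m\) is odd, we have \(\det(1+u) = 2^{|Q_i|/m}\) and \(\det(1+u^5) \le 2^{5|Q_i|/m}\).  So the factor belonging to this core lies between \(1\) and \(2^{5|Q_i|/m}\).  The core has infinite order in \(G\) and the chain is residual, so \(m \rightarrow \infty\).  Thus \(\log \tau(M;\omega \otimes V) = o(|Q_i|)\).
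\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The manifold \(N\) is hyperbolic by Proposition~\ref{prop:hyperbolic}.  The subgroups \(G_i \cap \pi_1(N)\) form a residual chain.  Since \(|Q_i|\) is odd, they have index \(|Q_i|\) in \(\pi_1(N)\), and the corresponding manifold \(N_i\) is the orientation covering of \(M_i\).  We have
\[ C_*(N_i;\C_\omega) \cong C_*(M_i;\C_\omega) \oplus C_*(M_i;\C_{\omega w}). \]
By Poincar\'e duality on \(M_i\), the second summand is acyclic like the first and has the same torsion.  Hence \(N_i\) is \(\C_\omega\)-acyclic and \(\tau(N_i;\C_\omega) = \tau(M_i;\C_\omega)^2\).  For small enough \(\eta\), Proposition~\ref{prop:estimate} gives the theorem.
\end{proof}

For the next two proofs we recall two standard facts about a matrix \(A\) over an integral group ring and a residual chain with indices \(n_i\), see \cite{Lueck:Approximating} and \cite[Chapter~13]{Lueck:Book}.  The singular value distributions of the reductions \(A_i\), divided by \(n_i\), have uniformly bounded support and converge weakly to the spectral measure of \(|A|\).  Moreover,
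\begin{equation} \label{eq:usc}
\limsup_{i \rightarrow \infty} \frac{\log \detp A_i}{n_i} \le \log \detfk A.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:untwisted}]
Let \((N_i)\) be the tower just constructed and let \(N_i' \rightarrow N_i\) be the double covering given by \(\omega\).  It is connected because \(\omega \neq 1, w\) and \(|Q_i|\) is odd.  So \((N_i')\) is another tower over \(N\).  Splitting chains and differential forms into even and odd parts, and using the Cheeger--M\"uller theorem on the odd part, we get
\begin{equation} \label{eq:double}
\tau(N_i') = \tau(N_i)\, \tau(N_i;\C_\omega) \quad \text{and} \quad \tauan(N_i') = \tauan(N_i)\, \tau(N_i;\C_\omega).
\end{equation}
On the other hand \(\vol(N_i') = 2\vol(N_i)\).  If \(\varepsilon < 1/6\pi\), then neither formula in \eqref{eq:conjecture} can hold for both towers.

It remains to prove the upper bound.  With trivial coefficients, \(d_1 d_1^*\) and \(d_3^* d_3\) are the Laplacians of the 1-skeleton of \(N_i\) and of the dual 1-skeleton.  For Laplacians of locally convergent connected graphs of bounded degree, the normalized logarithm of \(\detp\) converges to its \(\ell^2\)-counterpart, by the matrix-tree theorem and a theorem of Lyons \cite{Lyons}.  Applying \eqref{eq:usc} to \(d_2\), we obtain \(\limsup \log \tau(N_i)/\vol(N_i) \le 1/6\pi\).  Now \eqref{eq:double} gives the claim.
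\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Let \(n_i = |Q_i|\) and let \(d_k^{(2)}\) be the \(\ell^2\)-differentials of the universal covering of \(N\).  Twisting by \(\omega\) changes them by a unitary equivalence only.  The function which equals \(\log \sigma\) for \(\sigma \ge \delta\) and vanishes for \(\sigma < \delta\) is lower semicontinuous.  So weak convergence gives
\[ \liminf_{i \rightarrow \infty} \frac{1}{n_i} \sum_{\sigma \ge \delta} \log \sigma \ge \log \detfk d_2^{(2)}. \]
By the definition of \(\tau\) we have
\[ \sum_{0 < \sigma < \delta} \log \frac{1}{\sigma} = \sum_{\sigma \ge \delta} \log \sigma - \log \detp d_1 - \log \detp d_3 - \log \tau(N_i;\C_\omega). \]
Divide by \(n_i\), apply \eqref{eq:usc} to \(d_1\) and \(d_3\), and apply Theorem~\ref{thm:main} to the last term.  The lower limit is then at least \(\vol(N)/6\pi - \varepsilon \vol(N)\).
\end{proof}

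\section{Determinants over free groups and knot groups}
\label{sec:groups}

For a free group the hypotheses of Proposition~\ref{prop:chain} come at no cost.  In order to pass to larger groups afterwards, we let the chain start inside a prescribed subgroup.

\begin{proposition} \label{prop:free}
Let \(F\) be a free group of finite rank with distinct basis elements \(a\) and \(t\).  Let \(F'\) be a normal subgroup of finite index \(m\) and set
\[ A = 1 - 2(1-a^m)\,t. \]
Then \(\detfk A \ge 2\), and for every \(\eta > 0\) there is a residual chain \((F^i)\) of \(F\), contained in \(F'\), with \(\detp A_i \le 5^{\eta [F:F^i]}\) for all \(i\).
\end{proposition}

\begin{proof}
Let \(X\) be the wedge of circles with fundamental group \(F\) and let \(Y\) be obtained by cutting the circle \(t\) at its midpoint.  Then \(X_\infty\) is a line with loops attached at the integers.  A nontrivial element of \(\pi_1(X_\infty)\) involves finitely many loops and survives in a finite quotient that kills all others.  So there is a separating set.

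Given a local system on a stretch, transport vectors along the line and apply \(1 - a^m\) at every vertex, with \(a\) the loop at that vertex.  Call the local system opaque if the resulting map from one end to the other is zero.  This is a notion of opacity, and a representation is opaque if and only if \((1-a^m)t\) acts nilpotently.  Since \(a^m \in F'\), we have \(\beta(F') = 1\).  Proposition~\ref{prop:chain} gives a chain with \(\beta(F^i) \ge 1 - \eta\).  On the opaque isotypic components \(A_i\) is unipotent, and on the others it has norm at most five.  This proves the upper bound.

The logarithm of the classical Fuglede--Kadison determinant of \(\zeta - 2(1-a^m)t\) is a subharmonic function of \(\zeta \in \C\) \cite{Brown}.  It is rotation invariant, because multiplying \(t\) by a scalar of modulus one defines a trace preserving automorphism of the group von Neumann algebra.  So its value at \(\zeta = 1\) is at least its value at \(\zeta = 0\).  The latter is \(\log 2\), as \(1 - a^m\) has Mahler measure one.
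\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
For free groups take \(F' = F\) in the proposition.  So let \(G\) be the fundamental group of an orientable hyperbolic 3-manifold of finite volume, with cusp subgroups \(P_1, \ldots, P_k\), where possibly \(k = 0\).  By \cite{MOY} there is a nonabelian free subgroup \(F = P_0\) of finite rank such that \(G\) is hyperbolic relative to \(P_0, \ldots, P_k\).  By Agol and Wise \cite{Agol,Wise}, the group \(G\) is virtually compact special.

Given finite index normal subgroups \(L_j\) of \(P_j\), let \(\overline{G}\) be the quotient of \(G\) by their normal closure.  Einstein's relative version \cite{Einstein} of Wise's malnormal special quotient theorem provides finite index normal subgroups \(P_j'\) of \(P_j\) such that \(\overline{G}\) is virtually special, hence residually finite, whenever \(L_j \le P_j'\) for all \(j\).  By Osin's filling theorem \cite{Osin}, the groups \(P_j/L_j\) embed into \(\overline{G}\) and a given element \(1 \neq \gamma \in G\) survives in \(\overline{G}\), provided that the \(L_j\) avoid a certain finite set of nontrivial elements.

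Take \(A\) and \((F^i)\) from Proposition~\ref{prop:free} with \(F' = P_0'\) and \(5^\eta \le 1 + \varepsilon\).  We use \(L_0 = F^i\) and sufficiently deep subgroups \(L_1, \ldots, L_k\).  Then for every \(\gamma \neq 1\) and all large \(i\) we find a finite index normal subgroup of \(G\) which misses \(\gamma\) and meets \(F\) precisely in \(F^i\).  Enumerating the elements \(\gamma\) and intersecting, we get a residual chain of \(G\) whose intersections with \(F\) form a subsequence of \((F^i)\).  Induction from \(F\) to \(G\) changes neither \(\detfk A\) nor the normalized finite determinants, which completes the proof.
\end{proof}

Several natural cases lie outside the reach of our construction.  The element in Theorem~\ref{thm:groups} is not a differential of the knot complement, so in the setting of \cite{Kammeyer:Shrinkage} one would like to know the following.

\begin{itemize}
\item \emph{Is there a hyperbolic knot whose \(\ell^2\)-torsion is not approximated along some tower?}
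\end{itemize}

The solid Klein bottles were essential for making the transfer map singular.  We see no substitute for them without an orientation reversing symmetry.

\begin{itemize}
\item \emph{Does \eqref{eq:conjecture} hold if no finite covering of \(N\) has an orientation reversing isometry?}
\end{itemize}

Finally, separating sets do not exist for free abelian groups of rank at least two.  There the size of small singular values is a Diophantine problem, as it is for shrinkage rates.

\begin{itemize}
\item \emph{Do determinants of integer matrices approximate along every residual chain of \(\Z^2\)?}
\end{itemize}

\end{document}
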